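\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\C}{\mathfrak C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\A}[1]{\ensuremath{(\mathrm A_{#1})}}
\newcommand{\fin}{\perp^{\mathrm f}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Atomic Toposes with a Unique Point:\\ Relative Categoricity Is Decided Below $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be a countable complete first-order theory with a distinguished predicate $P$. Once uniqueness holds for countable models, the models of $T$ with a prescribed $P$-part are the points of a connected atomic topos. The theory is relatively categorical when none of these toposes has two non-isomorphic points. We give conditions \A{n} on the countable models of $T$, and we prove in ZFC that \A{n} holds exactly when $T$ is categorical over $P$ in $\aleph_0,\dots,\aleph_n$. We deduce that categoricity over $P$ in every $\aleph_n$ implies categoricity over $P$ in every cardinal, and that relative categoricity is absolute. The bound $\aleph_\omega$ is optimal by examples of Hart and Shelah. Earlier arguments of this kind used cardinal arithmetic or forcing.
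\end{abstract}

\tableofcontents
\vspace{1em}

This article starts from the question of when an atomic site has a Fra\"iss\'e limit, and when this limit is unique. A connected atomic topos may have many points, or none. Answering a question of \cite{DLR24}, Marqu\`es \cite{Mar25} showed that strong finiteness conditions do not settle the matter: the pointless Malitz--Gregory topos of \cite{Mak82} has a co-well-founded category of atoms and is locally finitely presentable. We show that there is an exact criterion, of a different nature, for atomic toposes that come in a first-order definable family.

Such a family is given by a countable complete theory $T$ with a unary predicate $P$. Its members are indexed by the models $N$ of the theory of $P$, and their points are the models $M$ of $T$ with $P(M)=N$. Following Gaifman \cite{Gai74}, $T$ is \emph{relatively categorical} if every isomorphism between the $P$-parts of two models extends to an isomorphism of the models. We say that $T$ is \emph{categorical over $P$ in $\kappa$} if this holds when the two models and their $P$-parts have cardinality $\kappa$. Our main result is that categoricity over $P$ in $\aleph_0,\aleph_1,\aleph_2,\dots$ implies relative categoricity, with no set-theoretic hypothesis.

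An example shows what can go wrong. Let $P$ consist of an infinite set $\Omega$ and the group $\Gamma$ of finitely supported functions $\Omega\to\mathbb Z/2$. Over each $i\in\Omega$, put two $\Gamma$-torsors $X_i$ and $Y_i$, with pairings $X_i\times Y_j\to\mathbb Z/2$ such that
\[\langle x+\gamma,y+\gamma'\rangle=\langle x,y\rangle+\gamma(j)+\gamma'(i).\]
A choice of base points gives a matrix $\Omega\times\Omega\to\mathbb Z/2$, well defined up to row-finite and column-finite matrices. If $\Omega$ is countable, every matrix is trivial in this sense. If $\Omega$ is uncountable, the constant matrix $1$ is not. The failure is already visible in countable models: if $U$ is an elementary submodel and $i\notin U$, then the type of an element of $X_i$ over $U\cup P$ is not isolated. Our condition \A{n} forbids this behavior over suitable unions of $n$ submodels.

Hart and Shelah \cite{HS90} built, for every $k$, a theory that is categorical over $P$ up to $\aleph_k$ and is not relatively categorical; see also \cite{BK09}. So no bound smaller than $\aleph_\omega$ is possible. The closest positive results are due to Shelah. For sentences of $L_{\omega_1,\omega}$, he proved that categoricity in all the $\aleph_n$ implies categoricity everywhere, assuming $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$ \cite{She83}. Over a predicate, continuing \cite{PS85}, he obtained a structure theory from the assumption that $T$ remains categorical in forcing extensions \cite{She86}. The structure side was extended in \cite{SU25}. Pillay \cite{Pil26} treats the almost internal case and asks for a condition equivalent to relative categoricity.

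The sufficiency of our criterion follows Shelah's induction on cardinals and dimensions, and the new part is its necessity in ZFC. Three ideas from elsewhere enter there: the use of fresh generators along $\omega_n$, as in Mitchell's computation of cohomological dimensions \cite{Mit73}; a back-and-forth form of Effros' theorem \cite{Eff65}; and a commutator argument modeled on the one in \cite{BHHKK14}.

In \S\ref{sec:orbits}, we describe the atoms and an independence relation between them. The criterion is stated in \S\ref{sec:criterion}, where we prove that it is sufficient. In \S\ref{sec:standard}, we show that any failure of the criterion can be found in an Ehrenfeucht--Mostowski model. In \S\ref{sec:necessary}, we show that this is incompatible with categoricity in $\aleph_n$.

\paragraph{Notations} As in \cite{Pil26}, $T$ has quantifier elimination in a countable relational language, and $P$ is infinite. We work in a sufficiently saturated and homogeneous model $\C$, and we write $P$ for $P(\C)$. Models are small elementary substructures of $\C$, and tuples are finite. We write $x\equiv_A y$ when $x$ and $y$ have the same type over $A\cup P$.

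\section{Orbits and their atomic topos}\label{sec:orbits}

By \cite{Pil83} (see also \cite[\S1]{Pil26}), $T$ is categorical over $P$ in $\aleph_0$ if and only if the following holds.
\begin{itemize}
\item[\A0] Every model $V$ is atomic over $P(V)$.
\end{itemize}
We assume \A0 from now on. The \emph{orbit} of a tuple $x$ is $[x]=\{x' : x'\equiv_\emptyset x\}$. If $x$ lies in a model $V$, then a formula isolating $\tp(x/P(V))$ defines $[x]$, by elementarity. A partial map is \emph{over $P$} if it preserves orbits. By saturation, a small map over $P$ extends to any larger small domain. Given $N\prec P$, an orbit is \emph{$N$-rational} if it is definable over $N$.

Given tuples $x,e,b$, let $Z(x,e,b)$ be the union of the orbits $[x',b]$ for $x'\equiv_e x$. It is the set of $(x',b')$ such that $(x',e')\in[x,e]$ and $(b',e')\in[b,e]$ for some $e'$. Hence it is definable over the parameters of these two orbits.

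\begin{lem}\label{lem:finite}
Let $Z$ be a union of orbits that is definable over a model $V$. If $Z$ contains a small number of orbits, then it contains finitely many and they all meet $V$. Otherwise, for some formula $\varphi$, the tuples of $Z$ have infinitely many $\varphi$-types over $P$.
\end{lem}

\begin{proof}
A small cover of $Z$ by definable sets has a finite subcover. In that case the orbits that meet $V$ are defined over $V$ and cover $Z\cap V$, hence $Z$. If every formula $\varphi$ gives finitely many $\varphi$-types, there are at most $2^{\aleph_0}$ orbits.
\end{proof}

Write $A\perp_C B$ if, for every tuple $a$ of $A$, $a'\equiv_C a$ implies $a'\equiv_{C\cup B}a$. This relation is symmetric, because maps over $P$ extend. It is transitive: $A\perp_C B\cup B'$ if and only if $A\perp_C B$ and $A\perp_{C\cup B}B'$. Since orbits are definable, compactness gives:
\begin{equation}\label{eq:compact}
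\text{if $x\perp_C b$, there is a tuple $e$ of $C$ such that $x'\equiv_e x$ implies $x'\equiv_b x$.}
\end{equation}
A \emph{base} of $x$ in a set $D$ is a tuple $e$ of $D$ such that $x\perp_e D$. There is one exactly when $\tp(x/D\cup P)$ is isolated.

\begin{lem}\label{lem:base}
Let $D\subseteq D'$ and suppose that $x$ has a base in $D'$. Then $x$ has a base in $D$ in each of the following cases:
\begin{enumerate}
\item $x\perp_D D'$;
\item every tuple of $D'$ has a base in $D$;
\item there are models with $(V,D)\prec(V',D')$ and $x$ lies in $V$.
\end{enumerate}
In the third case, every base of $x$ in $D$ is also a base in $D'$.
\end{lem}

\begin{proof}
The first case follows from \eqref{eq:compact}, and the second from symmetry and transitivity. In the third, let $e$ be a base in $D'$ and let $\chi(y,e,c)$ define $\{y : y\equiv_e x\}$, with $c$ in $P(V')$. By elementarity, there are $e'$ in $D$ and $c'$ in $P(V)$ such that $x$ satisfies $\chi(y,e',c')$ and this formula implies every $\chi(y,b,z)$ satisfied by $x$, for $b$ in $D'$ and $z$ in $P(V')$. In particular it implies $\chi(y,e,c)$, so $e'$ is a base. Finally, for $x$ and $e$ in $V$, the condition $x\perp_e b$ is a conjunction of formulas in $b$ over $V$. This gives the last claim.
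\end{proof}

We also need a weaker relation. Write $x\fin_e B$ if, for every tuple $b$ of $B$, the tuples $x'\equiv_e x$ have finitely many types over $e\cup b\cup P$. For a single tuple $b$, this says that the fiber product of $[x,e]$ and $[b,e]$ over $[e]$ has finitely many orbits, which is symmetric in $x$ and $b$.

\begin{lem}\label{lem:generic}
Let $N\prec P$ and $A\supseteq N$ be countable, and suppose that the tuples of $A$ have $N$-rational orbits. Then there is a countable model $V\supseteq A$ with $P(V)=N$.

Suppose given in addition countably many pairs $(\mathcal B,R)$, where $\mathcal B$ is a set of tuples of $A$ and $R$ is a set of orbits. Then $V$ can be chosen so that the following holds for each pair. If $x$ lies in $V$ and $[x,b]\in R$ for all $b\in\mathcal B$, then there is a tuple $s$ of $A\setminus N$ such that, for all $b\in\mathcal B$, every $N$-rational orbit in $Z(x,s,b)$ belongs to $R$.
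\end{lem}

\begin{proof}
By rationality, every $A$-definable subset of $P$ is $N$-definable, so it meets $N$ if it is not empty. Hence the partial type of an element of $P\setminus N$ is not isolated over $A$.

Given $(\mathcal B,R)$, let $\Sigma(x)$ say that $(x,b)\notin r$ for every $b\in\mathcal B$ and every $N$-rational orbit $r\notin R$. Add to $\Sigma$ the negations of all formulas over $A$ that imply $\Sigma$. The resulting partial type is not isolated. Apply the omitting types theorem to all these types. A realization of $\Sigma$ in $V$ then satisfies a formula implying $\Sigma$, and we take for $s$ its parameters outside $N$.
\end{proof}

\begin{rmq}\label{rmq:topos}
For any $N\prec P$, consider the category of $N$-rational orbits and $N$-definable maps. By Lemma~\ref{lem:generic}, every non-empty $N$-definable set contains an $N$-rational orbit. Applying this to fiber products shows that the category carries the atomic topology. Let $\mathcal E_N$ be the resulting connected atomic topos.

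A model $M$ with $P(M)=N$ gives the point $r\mapsto r\cap M$. Conversely, a point is a filtered system of tuples with rational orbits that realizes every rational extension. Its union is a model with $P$-part $N$, by the Tarski--Vaught test. Thus $T$ is relatively categorical if and only if each $\mathcal E_N$ has at most one point up to isomorphism. We work with the models in the proofs.
\end{rmq}

\section{A categoricity criterion}\label{sec:criterion}

A set $A$ \emph{retracts onto} $A_0\subseteq A$ \emph{along} $U_1,\dots,U_m$ if every formula over $A_0$ that is satisfied by a tuple $b$ of $A$ is satisfied by a tuple $b'$ of $A_0$ such that $b_k\in U_l$ implies $b'_k\in U_l$. The entries of $b$ that lie in $A_0$ can always be left in place.

A \emph{frame} is a finite sequence $(U_1,\dots,U_m)$ of small sets, its \emph{faces}, such that $\C$ retracts onto each face along the earlier ones. The faces are models by the Tarski--Vaught test. Their union is the \emph{boundary} of the frame. Our criterion consists of the following conditions.
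\begin{itemize}
\item[\A{n}] \A0 holds, and every tuple has a base in the boundary of every frame of length at most $n$.
\end{itemize}

\begin{thm}\label{thm:levels}
Let $n<\omega$. Then $T$ is categorical over $P$ in $\aleph_0,\dots,\aleph_n$ if and only if \A{n} holds.
\end{thm}

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item $T$ is relatively categorical.
\item $T$ is categorical over $P$ in $\aleph_n$ for every $n<\omega$.
\item \A{n} holds for every $n<\omega$.
\end{enumerate}
In particular, relative categoricity is absolute between transitive models of ZFC containing $T$.
\end{thm}

\subsection{Independence in frames}

A subsequence of a frame is a frame. If a model $V$ contains a frame $(U_1,\dots,U_m)$, then any elementary substructure of $(V,U_1,\dots,U_m)$ can be appended to the frame. Intersecting all faces with one face $X$ also gives a frame: to retract onto $U\cap X$, retract first onto the earlier of $U$ and $X$, then onto the later one. Finally, being a frame is a first-order property of any structure $(A,U_1,\dots,U_m)$ containing the faces, since the entries of $b$ that lie in no face can be existentially quantified.

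A \emph{system} of length $m$ is a set $A=N\cup U_1\cup\dots\cup U_m$, where $N\prec P$, the $U_l$ form a frame, and the tuples of $A$ have $N$-rational orbits. Then $A\cap P=N$. A \emph{completion} of $A$ is a model $V\supseteq A$ with $P(V)=N$ and $|V|=|A|$. A subset $A_0\subseteq A$ is a \emph{subsystem} if the traces of $N,U_1,\dots,U_m$ make it a system and $A$ retracts onto it along $U_1,\dots,U_m$.

\begin{lem}\label{lem:step}
Assume \A{m}. Let $A_0$ be a subsystem of a system $A$ of length $m$, and let $V\supseteq A_0$ be a model with $P(V)=A_0\cap P$. Then $V\perp_{A_0}A$ and $V\cap U_l=A_0\cap U_l$. Moreover, $A\cup V$ is a system with frame $(U_1,\dots,U_m,V)$.
\end{lem}

\begin{proof}
A tuple $x$ of $V$ has a base $e$ in $A_0$, and $[x,e]$ is defined over $P(V)\subseteq A_0$. So a formula $\chi(y)$ over $A_0$ isolates $\tp(x/A_0\cup P)$. For each formula $\varphi$, the statement that $\chi(y)$ decides $\varphi(y,b,z)$ for all $z$ in $P$ holds for all $b$ in $A_0$. By retraction, it holds for all $b$ in $A$. Thus $\chi$ isolates $\tp(x/A\cup P)$. This gives the independence, and the rationality of the tuples of $A\cup V$.

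If $\varphi(x,b)$ holds with $b$ in $A$, retract $b$ using the formula $\forall y\,(\chi(y)\to\varphi(y,b))$. This shows that $V$ can be appended to the frame. Taking $\varphi$ to be $x=b$ gives the intersections.
\end{proof}

\begin{lem}\label{lem:indep}
Assume \A{n-1}. In a frame, let $V$ be an intersection of faces and let $B$ be a union of faces. Suppose that each face used in $V$ contains all but at most $n-1$ of the faces used in $B$. Then $V\perp_{V\cap B}B$.
\end{lem}

\begin{proof}
Suppose first that $V$ is a single face. The faces contained in $V$ can be dropped, and added back to the base afterwards. So we may assume that the frame consists of $V$ and the faces of $B$, and has length at most $n$. We argue by induction on this length.

Let $Y$ be the last face and let $C$ be the union of the others. Lemma~\ref{lem:step}, with $A_0=P(Y)\cup(C\cap Y)$, gives $Y\perp_{Y\cap C}C$. If $Y=V$, we are done. Otherwise, write $C=V\cup B'$, so that $B=B'\cup Y$. We obtain $V\perp_{(V\cap B)\cup B'}Y$. By induction, $V\perp_{V\cap B}B'$. Transitivity concludes.

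In general, let $X$ be one of the faces used in $V$. The first case gives $V\perp_{X\cap B}B$. Intersecting the frame with $X$ and using induction on the number of faces in $V$, we get $V\perp_{V\cap B}X\cap B$. Transitivity concludes again.
\end{proof}

\subsection{The criterion is sufficient}

\begin{prop}\label{prop:completions}
Let $A$ be a system of length $m$ and cardinality $\aleph_k$.
\begin{enumerate}
\item If $k=0$ or \A{m+k-1} holds, then $A$ has a completion.
\item If \A{m+k} holds, then any two completions of $A$ are isomorphic over $A$.
\end{enumerate}
If all the \A{n} hold, both conclusions are true for systems of any cardinality.
\end{prop}

\begin{proof}
We argue by induction on $|A|$, for all lengths at once. If $A$ is countable, existence is Lemma~\ref{lem:generic}. Uniqueness holds because the completions are countable and atomic over $A$.

Otherwise, by the L\"owenheim--Skolem theorem, $A$ is the union of a continuous chain of smaller subsystems $A_i$. Given a completion $V_i$ of $A_i$, Lemma~\ref{lem:step} shows that $A_{i+1}\cup V_i$ is a smaller system of length $m+1$. Let $V_{i+1}$ be a completion of it, and take unions at limits. This proves existence.

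Given two completions $V$ and $V'$, we can choose the chain so that they are unions of continuous chains of completions $V_i$ and $V_i'$ of $A_i$. Let $f\colon V_i\to V_i'$ be an isomorphism over $A_i$. By Lemma~\ref{lem:step}, its union with the identity of $A_{i+1}$ is over $P$. By uniqueness for the system $A_{i+1}\cup V'_i$, it extends to an isomorphism $V_{i+1}\to V'_{i+1}$. The union of these maps is an isomorphism $V\to V'$ over $A$.
\end{proof}

The case $m=0$ is one direction of Theorem~\ref{thm:levels}. The other direction occupies \S\ref{sec:standard} and \S\ref{sec:necessary}.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:levels}]
Only $3\Rightarrow1$ needs an argument. Let $V_0\prec V$ have the same $P$-part. An element $x$ of $V$ has a base $e$ in $V_0$, and $[x,e]$ is defined over $V_0$. So some $x'\equiv_e x$ lies in $V_0$, and then $x'\equiv_{V_0}x$ forces $x=x'$. Hence $V_0=V$. It follows that every model has the cardinality of its $P$-part, and Proposition~\ref{prop:completions} applies.

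By Lemma~\ref{lem:base}, it suffices to check \A{n} on countable structures $(V,U_1,\dots,U_m)$. Condition 3 is therefore a $\Pi^1_1$ statement about $T$, and such statements are absolute.
\end{proof}

\section{Standard frames}\label{sec:standard}

In this section, $n\geq1$ and \A{n-1} holds.

A \emph{blueprint} is a functor $E$ from linear orders to models of $T$ and elementary embeddings that preserves directed unions and finite intersections, and such that $|E(J)|=|P(E(J))|=|J|+\aleph_0$. Each tuple of $E(J)$ lies in $E(u)$ for some finite $u\subseteq J$, called a \emph{support}. We write it $\tau(u)$, where $\tau$ ranges over a countable set of \emph{terms}. The type of a family of such tuples depends only on the terms and on the relative order of the supports.

Let $J=I+Q_m+\dots+Q_1$, where the summands are non-empty dense orders without endpoints. Then the models $U_l=E(J\setminus Q_l)$ form a frame. To retract onto $U_l$, slide the finitely many relevant points of $Q_l$ to the top of the summand on its left. We call this frame \emph{standard} when $m=n$ and the summands are countable. The standard frame of $E$ is unique up to isomorphism.

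We will need the following property, which provides elements that depend on all the $Q_l$ at once.
\begin{itemize}
\item[(F)] Let $J_0,\dots,J_n$ be subsets of a linear order $J$. Suppose that $J_0\not\subseteq J_m$ for $m\geq1$, and that $J_0\setminus J_1$ is cofinal in $J_0$ and has no maximum. Let $x$ be a tuple of $E(J)$, and let $Z$ be an infinite union of orbits that is definable over $E(J_0)$. Then $Z$ contains a tuple $z$ of $E(J_0)$ such that $[z]\neq[x,b]$ for all tuples $b$ of $E(J_1)\cup\dots\cup E(J_n)$.
\end{itemize}

\subsection{Reduction to standard frames}

Fix a non-principal ultrafilter $\U$ on $\omega$. Given a structure $W$ and a linear order $I$, let $W^I$ be the iterated ultrapower \cite[\S6.5]{CK90}. Our convention is that $W^{\{i\}+u}=(W^u)^\U$ for finite $u$, and $W^I$ is the directed union of the $W^u$. Order embeddings induce elementary embeddings, $W^I\cap W^{I'}=W^{I\cap I'}$, and $W^{I+u}=(W^u)^I$ for finite $u$.

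\begin{prop}\label{prop:standard}
If \A{n} fails, there is a blueprint $E$ satisfying \textup{(F)} such that some tuple of $E(J)$ has no base in the boundary of the standard frame.
\end{prop}

\begin{proof}
\step{Step 1: ultrapowers.} A \emph{framed model} $\mathbf V=(V;U_1,\dots,U_m)$ is a model containing a frame. Call it \emph{atomic} if every tuple of $V$ has a base in the boundary. Its \emph{derivative} is the framed model $(V^\U;U_1^\U,\dots,U_m^\U,V)$, and $\mathbf V^{(k)}$ denotes the $k$-th derivative.

Let $\mathbf V$ be countable with $1\leq m\leq n$. Put $k=n-m$ and $\mathbf W=(U_m;U_1\cap U_m,\dots,U_{m-1}\cap U_m)$. We claim that if $\mathbf W^{(k+1)}$ is atomic, then so is $\mathbf V^{(k)}$.

By retraction and $\aleph_1$-saturation, we can embed $V$ in $V^+=U_m^\U$ over $U_m$ so that $U_l\subseteq(U_l\cap U_m)^\U$ for $l<m$. Let $B=U_1\cup\dots\cup U_{m-1}$ and $B^+=(B\cap U_m)^\U$. Denote the $k$-fold ultrapower by a star, and let $C$ be the union of the last $k$ faces of $\mathbf W^{(k+1)}$. The boundary of $\mathbf W^{(k+1)}$ is then $B^{+*}\cup U_m^*\cup C$. It contains
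\[D=B^*\cup U_m^*\cup C.\]
A tuple $b$ of $B^{+*}$ has a base in $B^*\cup C$, since this is the boundary of $(V^+;U_1,\dots,U_{m-1})^{(k)}$, which has length $n-1$. As $U_m\cap B^+\subseteq B$, Lemma~\ref{lem:indep} applied to $\mathbf W^{(k+1)}$ gives $U_m^*\perp_{B^*\cup C}b$. So $b$ has a base in $D$. By Lemma~\ref{lem:base}, every tuple of $V^{+*}$ has a base in $D$.

Now apply Lemma~\ref{lem:indep} to $(V^+;U_1,\dots,U_m,V)^{(k)}$. It gives $V^*\perp_{V^*\cap D}D$, and $V^*\cap D$ is the boundary of $\mathbf V^{(k)}$. Lemma~\ref{lem:base} proves the claim.

Since \A{n} fails, some countable framed model of length $n$ is not atomic. Applying the claim $n$ times, we find a countable model $W$ and a tuple $x$ of $W^{\bar q}$, where $\bar q=\{q_n<\dots<q_1\}$, such that $x$ has no base in $\bigcup_m W^{\bar q\setminus\{q_m\}}$.

\step{Step 2: dense orders.} For a linear order $L$, let $K(L)$ be $L^n$ with the opposite of the lexicographic order. Take $J=I+Q_n+\dots+Q_1$, with summands isomorphic to $\Q$ and $q_m\in Q_m$. Put $I'=K(I)+I$.

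The model $W^{I'+\bar q}$, with the faces obtained by omitting one $q_m$, is an elementary extension of the framed model of Step~1. So $x$ has no base in its boundary.

In $W^{I'+Q_n+\dots+Q_1}$, let $U_m$ be obtained by omitting $Q_m$, and let $V_m$ be obtained by omitting $Q_m\setminus\{q_m\}$. Then $(U_1,V_1,\dots,U_n,V_n)$ is a frame. Indeed, let $u\subseteq Q_{m-1}+\dots+Q_1$ be finite. With predicates for $U_l$ and $V_l$, $l<m$, the structure $W^{I'+Q_n+\dots+Q_m+u}$ is an iterated ultrapower of $W^u$, and the traces of $U_m$ and $V_m$ are elementary substructures of it.

We have $U_m\subseteq V_m$ and $\bigcap_m V_m=W^{I'+\bar q}$. By Lemmas~\ref{lem:indep} and~\ref{lem:base}, $x$ has no base in $\bigcup_m U_m$.

\step{Step 3: extra indices.} Let $E^*(L)=W^{K(L)+L}$. Consider now
\[U_m=E^*(J\setminus Q_m)\subseteq V_m=W^{K(J\setminus Q_m)+J}.\]
Again $(U_1,V_1,\dots,U_n,V_n)$ is a frame. We retract onto $U_m$ by sliding points out of $Q_m$, and onto $V_m$ by doing so in the part $K(J)$ only. The intersection of the $V_m$ is $W^{K(I)+J}$, the model of Step~2. By the same two lemmas, $x$ has no base in $\bigcup_m E^*(J\setminus Q_m)$.

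\step{Step 4: countability.} Take a countable $\mathcal H\prec H(\theta)$ containing $W,\U,J$ and $x$. Let $E$ be the subfunctor of $E^*$ with $E(k)=E^*(k)\cap\mathcal H$ for finite ordinals $k$. It is a blueprint, and $E(J)=E^*(J)\cap\mathcal H$. By Lemma~\ref{lem:base}, $x$ has no base in its standard boundary.

It remains to check (F), whose notation we now use. Let $Z$ be defined over $E(u)$, with $u\subseteq J_0$ finite. Choose $j_m\in J_0\setminus J_m$, with $j_1$ above $u$ and outside a support of $x$. The index $t=(j_1,\dots,j_n)$ is smaller than all of $K(u)+u$, so $W^{\{t\}+K(u)+u}=E^*(u)^\U$.

By Lemma~\ref{lem:finite}, $Z\cap E^*(u)$ contains a sequence of tuples with distinct $\varphi$-types over $P$. Its class in the ultrapower is a tuple $z\in Z$ whose orbit changes when $t$ is replaced by a new adjacent index. By elementarity of $\mathcal H$, such a $z$ exists in $E(u\cup\{j_1,\dots,j_n\})$. This replacement fixes $x$ and every $E(J_m)$ with $m\geq1$. Hence $[z]\neq[x,b]$.
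\end{proof}

\subsection{Homogeneity of the standard boundary}

Fix a blueprint $E$ satisfying (F), and its standard frame. We write
\[M=E(J),\qquad N=P(M),\qquad U_m=E(J\setminus Q_m),\qquad D=U_1\cup\dots\cup U_n.\]
Let $\Lambda$ be the group of permutations of $D$ that are over $P$ and preserve each face. A \emph{sorted tuple} is a tuple $b=(b_1,\dots,b_n)$, where $b_m$ is a tuple of $U_m$. We regard this splitting of the variables as part of the orbit of $b$.

\begin{lem}\label{lem:hom}
Every sorted tuple extends to a sorted tuple $e$ such that every sorted $e'\in[e]$ is $\psi(e)$ for some $\psi\in\Lambda$. We call such a tuple $e$ \emph{closed}.
\end{lem}

\begin{proof}
For non-empty $w\subseteq\{1,\dots,n\}$, put $U_w=\bigcap_{m\in w}U_m$ and $\partial_w=\bigcup_{m\notin w}(U_w\cap U_m)$. This is the boundary of a frame of length less than $n$. Any finite subset of $D$ lies in a finite $G\subseteq D$ such that
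\[G\cap U_w\perp_{G\cap\partial_w}\partial_w\quad\text{for all }w.\]
To get $G$, add bases in order of increasing $|w|$. If an element added for $w$ lies in some $U_{w'}$ treated earlier, then it lies in $\partial_{w'}$, so the earlier conditions persist. Let $e_m$ list $G\cap U_m$.

A sorted $e'\in[e]$ defines a map $f\colon G\to D$ over $P$ with $f(G\cap U_m)\subseteq U_m$. We define $\psi$ on the $U_w$ in order of decreasing $|w|$. When we reach $w$, $\psi$ already permutes $\partial_w$. By the choice of $G$, its union with $f|_{G\cap U_w}$ is over $P$. Since $U_w$ is countable and atomic over $\partial_w\cup P(U_w)$, this map extends to an automorphism of $U_w$ over $P$.

The models treated earlier lie in $\bigcup_{m\notin w}U_m$, which is independent from $U_w$ over $\partial_w$ by Lemma~\ref{lem:indep}. So the union of all the maps defined so far is still over $P$.
\end{proof}

\section{The criterion is necessary}\label{sec:necessary}

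We keep the notation of the last subsection. In addition to \A{n-1}, we assume that $T$ is categorical over $P$ in $\aleph_n$. Our aim is to show that every tuple of $M$ has a base in $D$.

There are three steps. We first copy a chosen completion of $N\cup D$ into many places of a model of size $\aleph_n$, and compare this model with a value of $E$. Taking the completion to be generic, we deduce that $\Lambda$ has open orbits on types. Commutators then allow us to fix the faces one at a time, until the group is trivial.

\subsection{A model of cardinality $\aleph_n$}

For $S\subseteq\omega_n$, write $E[S]=E(S\times\Q)$, with the lexicographic order. We call the sets $\{\alpha\}\times\Q$ \emph{blocks}. If $\Delta=\{\delta_m<\dots<\delta_1\}$ lies above an infinite set $S$, let $A[S,\Delta]$ be the system with $P$-part $P(E[S\cup\Delta])$ and faces $E[S\cup\Delta\setminus\{\delta_l\}]$. When $S$ is countable and $m=n$, it is a copy of $N\cup D$, and we identify the two.

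\begin{prop}\label{prop:twist}
Choose a completion $V[S,\Delta]$ of $A[S,\Delta]$ for every countably infinite $S$ and every $\Delta$ of size $n$ above it. Then for one of these completions $V=V[S,\Delta]$, there are sets $O_1,\dots,O_n\subseteq\omega_n$ and an embedding $h\colon V\to E[\omega_n]$ over $P$ with the following properties.
\begin{enumerate}
\item $O_m\cap(S\cup\Delta)=S\cup\Delta\setminus\{\delta_m\}$.
\item Every finite subset of $\omega_n\times\Q$ has an order embedding into $(S\cup\Delta)\times\Q$ that fixes the points already there and preserves membership in each $O_m\times\Q$.
\item $h(U_m)\subseteq E[O_m]$, and $h(V)\perp_{h(D)}D^+$, where $D^+=\bigcup_m E[O_m]$.
\item If $n=1$, then $S=O_1$ is an ordinal and $h(D)=D$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Construction.} Call $(S,\Delta)$ \emph{admissible of level $m$} if $|\Delta|=m$, and $S$ has no maximum and has cardinality and cofinality $\aleph_{n-m}$. We define a completion $V[S,\Delta]$ for each admissible pair, by descending induction on $m$. Level $n$ is given.

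Let $m<n$. Write $S$ as the union of a continuous chain $(S_i)_{i<\omega_{n-m}}$ of sets of size $\aleph_{n-m-1}$ with strictly increasing suprema. We arrange that $S_{i+1}=S_i\cup\{\delta(i)\}$ for limit $i$. The $A[S_i,\Delta]$ form a chain of subsystems. We build a continuous chain of completions $V_i$ of them as in Proposition~\ref{prop:completions}, with a special choice when $i$ has cofinality $\aleph_{n-m-1}$.

For such an $i$, the pair $(S_i,\Delta\cup\{\delta(i)\})$ is admissible of level $m+1$, and
\[A[S_i,\Delta\cup\{\delta(i)\}]=A[S_{i+1},\Delta]\cup E[S_i\cup\Delta].\]
By Proposition~\ref{prop:completions}, there is an isomorphism $E[S_i\cup\Delta]\to V_i$ over $A[S_i,\Delta]$. By Lemma~\ref{lem:step}, its union with the identity of $A[S_{i+1},\Delta]$ is over $P$. Extend this map to an embedding $g_i$ of $V[S_i,\Delta\cup\{\delta(i)\}]$ over $P$, and let $V_{i+1}$ be its image. Finally, put $V[S,\Delta]=\bigcup_i V_i$. All of this uses only \A{n-1}.

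\step{Descent.} Let $S^0=\omega_n$ and $\Delta^0=\emptyset$. By categoricity, there is an isomorphism $h_0\colon V[S^0,\Delta^0]\to E[\omega_n]$ over $P$.

For $m=1,\dots,n$ in turn, choose $Y_m\prec H(\theta)$ of size $\aleph_{n-m}$ that has the construction and all earlier choices as elements, and such that $i=Y_m\cap\omega_{n-m+1}$ is an ordinal of cofinality $\aleph_{n-m}$. Using the chain attached to $(S^{m-1},\Delta^{m-1})$, put
\[S^m=S_i=S^{m-1}\cap Y_m,\qquad \delta_m=\delta(i),\qquad \Delta^m=\Delta^{m-1}\cup\{\delta_m\},\qquad h_m=h_{m-1}\circ g_i.\]
We take $S=S^n$, $\Delta=\Delta^n$, $h=h_n$ and $O_m=\omega_n\cap Y_m$. Note that $E[O_m]=E[\omega_n]\cap Y_m$.

We have $\delta_l\in Y_m$ for $l<m$, by the choice of $Y_m$. The set $S$ and the $\delta_l$ with $l>m$ lie in $S^m\subseteq Y_m$. Also $\delta_m\in S^{m-1}\setminus S^m$. This proves~1.

Put $\sigma_m=\sup S^m$. By elementarity, each element of $O_m$ below $\sigma_{m-1}$ lies below an element of $S^m$. So the interval $[\sigma_m,\sigma_{m-1})$ misses $O_m$, and its only element in $S\cup\Delta$ is $\delta_m$. To obtain~2, send the points lying over this interval into the block of $\delta_m$, and the points below $\sigma_n$ into $S\times\Q$.

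Let $V^m$ be the image of $h_m$. Then $V^{m-1}\cap Y_m=h_{m-1}(V_i)\subseteq V^m$, which gives~4. By induction and Lemma~\ref{lem:step}, $V^m\cap Y_l$ is the image under $h_m$ of the $l$-th face, for $l\leq m$. The sequence
\[V^{m-1}\cap Y_1,\ \dots,\ V^{m-1}\cap Y_{m-1},\ V^m,\ V^{m-1}\cap Y_{m+1},\ \dots,\ V^{m-1}\cap Y_n\]
is a frame. For the first $m$ terms this is Lemma~\ref{lem:step}, and for the others it follows from elementarity of the $Y_l$. Lemma~\ref{lem:indep} gives $V^m\perp_{V^m\cap D^+}V^{m-1}\cap D^+$. By transitivity, $V^n\perp_{V^n\cap D^+}D^+$. This proves~3.
\end{proof}

\subsection{Controlling types by finite tuples}

For a tuple $x$ of $\C$, let
\[R(x)=\{[x,b] : b\text{ is a sorted tuple}\}.\]
This set depends only on the $\Lambda$-orbit of $\tp(x/D\cup P)$. Call $x$ \emph{rational} if all the orbits in $R(x)$ are $N$-rational. Say that a tuple $s$ \emph{controls} $x$ if $R(x')\subseteq R(x)$ for all $x'\equiv_s x$. This holds when $x\perp_s D$, and it is preserved when $s$ is enlarged.

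Control is transitive. Suppose that $e$ controls $s$ and $s$ controls $x$. Let $x'\equiv_e x$ and let $b$ be sorted. Choose $s'$ with $x's'\equiv_e xs$, then a sorted $b'$ with $[s',b]=[s,b']$, then $x''$ with $[x'',s,b']=[x',s',b]$. We get $x''\equiv_s x$, so $[x',b]=[x'',b']\in R(x)$.

\begin{prop}\label{prop:control}
Every rational tuple is controlled by a tuple of $D$.
\end{prop}

\begin{proof}[Proof for $n\geq2$]
\step{Step 1: a countable family.} Fix $S$ and $\Delta$ as in Proposition~\ref{prop:twist}. Given a tuple $y$ of $E[\omega_n]$ and sets $O_1,\dots,O_n\supseteq S$, let $R^+(y)$ be the set of $N$-rational orbits of the form $[y,b_1,\dots,b_n]$ with $b_m$ in $E[O_m]$. We claim that only countably many sets arise as $y$ and the $O_m$ vary.

Write $y=\tau(u)$, where $u$ meets the block of each $\delta_m$. An $N$-rational orbit has the form $[\tau'(w)]$ with $w\subseteq(S\cup\Delta)\times\Q$. Whether it lies in $R^+(y)$ depends on the terms, and on the order types over $u\cup w$ of the families of finite sets $v_m\subseteq O_m\times\Q$.

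To each open interval, attach the set of words $c_1\cdots c_r$, whose letters are subsets of $\{1,\dots,n\}$, for which the interval contains points $j_1<\dots<j_r$ with $j_k\in O_m\times\Q$ for all $m\in c_k$. The order types above are determined by the order on $u\cup w$, by the sets $O_m\times\Q$ containing each of its points, and by the words attached to the intervals between consecutive points.

If such an interval has an endpoint in $S\times\Q$, all words are attached to it. Otherwise its endpoints are infinite or lie in blocks met by $u$, and the words depend only on these blocks. So $R^+(y)$ is determined by $\tau$, the cuts of $u$ in $(S\cup\Delta)\times\Q$, the memberships of the points of $u$, and finitely many sets of words closed under subwords. There are countably many such cuts, since $S\cup\Delta$ is a countable well-order. By Higman's lemma \cite{Hig52}, a set of words over a finite alphabet that is closed under subwords is determined by finitely many excluded words. This proves the claim.

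Choose each $V[S,\Delta]$ by Lemma~\ref{lem:generic}, with $\mathcal B$ the set of sorted tuples and $R$ ranging over this family. Let $V$, $h$ and $O_1,\dots,O_n$ be given by Proposition~\ref{prop:twist}.

\step{Step 2: $R^+(hx)=R(x)$ for $x$ in $V$.} The inclusion $\supseteq$ holds because $h$ is over $P$. Conversely, let $r=[hx,b]\in R^+(hx)$. By \eqref{eq:compact} and property~3, there is a closed tuple $e$ such that
\begin{equation}\label{eq:implies}
he\in[e]\qquad\text{and}\qquad\forall y\ \big((y,he)\in[x,e]\to(y,b)\in r\big).
\end{equation}
This is a first-order statement about $(he,b)$, with parameters in $N$. Apply an order embedding $\pi$ as in property~2 to supports of $he$, of $b$ and of the parameters. Then $\pi he$ and $\pi b$ are sorted tuples of $D$, and they satisfy \eqref{eq:implies}. By Lemma~\ref{lem:hom}, some $\psi\in\Lambda$ sends $\pi he$ to $e$. Since $\psi$ is over $P$, we get $(x,\psi\pi b)\in r$. Hence $r\in R(x)$.

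\step{Step 3: conclusion.} Let $x$ lie in $V$. By Step~2 and the choice of $V$, there is $s$ in $D$ such that, for each sorted $b$, all the $N$-rational orbits of $Z(x,s,b)$ lie in $R^+(hx)$. Apply (F) with $J_0=(S\cup\Delta)\times\Q$ and $J_m=O_m\times\Q$. It shows that $Z(x,s,b)$ has finitely many orbits. They are then all $N$-rational, by Lemma~\ref{lem:finite}. Thus $s$ controls $x$.

Finally, since $n\geq2$, \A1 holds and every tuple of $\C$ has a base in $V$. This base controls it, and we conclude by transitivity of control.
\end{proof}

\begin{proof}[Proof for $n=1$]
Here \A1 is not available, and we use genericity at every stage instead. Build a continuous chain of countable models $(M_\beta)_{0<\beta<\omega_1}$ with $P(M_\beta)=P(E[\beta])$. We obtain $M_{\beta+1}$ by applying Lemma~\ref{lem:generic} to $M_\beta\cup P(E[\beta+1])$, with the following pairs. For $0<\delta\leq\beta$ and $y$ in $E[\omega_1]$, let $\mathcal B$ be the set of tuples of $M_\delta$, and let $R$ be the set of $P(E[\beta+1])$-rational orbits $[y,b]$ with $b$ in $E[\delta]$. There are countably many such pairs, because $y$ can be moved into $E[\beta+2]$ while fixing $E[\beta+1]$.

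By categoricity, we identify $\bigcup_\beta M_\beta$ with $E[\omega_1]$ over $P$. Choose $\delta$ with $M_\delta=E[\delta]$, and take this model as $D$. Let $x$ lie in $M_{\beta+1}$ with $\beta\geq\delta$. The argument of Step~3, with $J_0=(\beta+1)\times\Q$ and $J_1=\delta\times\Q$, shows that a tuple of $M_\beta$ controls $x$. By transitivity and induction on $\beta$, every tuple of $E[\omega_1]$ is controlled by a tuple of $D$. Since $(E[\delta+1],E[\delta])$ is a copy of $(M,D)$, the proposition holds for the tuples of $M$.

Now let $x$ be any rational tuple. By Lemma~\ref{lem:generic}, it lies in a completion of $N\cup D$. Use copies of this completion in Proposition~\ref{prop:twist}. We get $h(D)=D=E[S]$, and $hx$ lies in $E[\beta]$ for some countable $\beta>S$. As $(E[\beta],E[S])$ is a copy of $(M,D)$, some $e$ in $D$ controls $hx$. Then $h^{-1}e$ controls $x$.
\end{proof}

Let $\X$ be the space of types over $D\cup P$ of rational tuples, with the Stone topology. Suppose that $e$ lies in $D$ and controls a rational tuple $x$. Then every $x'\equiv_e x$ is rational, so $x\fin_e D$ by Lemma~\ref{lem:finite}. Hence
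\[\X(x,e)=\{\tp(x'/D\cup P) : x'\equiv_e x\}\]
is a profinite open subset of $\X$. These sets form a basis of the topology.

\begin{lem}\label{lem:open}
The orbits of $\Lambda$ on $\X$ are open.
\end{lem}

\begin{proof}
Let $x,x'$ be rational with $R(x')\subseteq R(x)$, and let $d'$ be sorted. We claim that $R(x,d)\subseteq R(x',d')$ for some sorted $d$.

Choose a closed tuple $e'$ that extends $d'$ and controls $(x',d')$. There is a sorted $e$ with $[x,e]=[x',e']$. Let $d$ be the part of $e$ corresponding to $d'$. By Lemma~\ref{lem:hom}, some $\psi\in\Lambda$ sends $e$ to $e'$. Let $x''$ realize the image of $\tp(x/D\cup P)$ under $\psi$. Then $x''\equiv_{e'}x'$, so $R(x,d)=R(x'',d')\subseteq R(x',d')$. This proves the claim, and in particular $[x,d]=[x',d']$.

The inclusion has been reversed, so we can apply the claim alternately on the two sides, exhausting each face on each side. This produces an element of $\Lambda$ that sends the type of $x$ to the type of $x'$. Hence $\X(x,e)$ lies in a single orbit when $e$ controls $x$.
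\end{proof}

\subsection{Fixing the faces one at a time}

An automorphism $\rho$ of $Q_m$ acts on $J$, hence on $M$ and on $\X$. It preserves every face, fixes $U_m$ pointwise and normalizes $\Lambda$. It is usually not over $P$. We first show that a tuple is almost independent from a suitable translate.

\begin{lem}\label{lem:shift}
For every tuple $x$ of $M$ and every $m$, there are an automorphism $\rho$ of $Q_m$ and a tuple $e$ of $D$ such that $x\fin_e D\cup\rho x$.
\end{lem}

\begin{proof}
Cut $Q_m$ as $Q'+Q''$, with both parts isomorphic to $\Q$, so that a support of $x$ misses $Q'$. Choose $\rho$ so that the corresponding support of $\rho x$ misses $Q''$. Now $J$ has $n+1$ summands after $I$, which give a frame $(X_1,\dots,X_{n+1})$. Let $V=E(J\setminus Q')$, and let $B$ be the union of the other $n$ faces. Then $x$ lies in $V$, and
\[V\cap B\subseteq D,\qquad D\cup\rho x\subseteq B.\]
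It suffices to find $e$ in $V\cap B$ with $x\fin_e B$. Put $C=X_1\cup\dots\cup X_n$. We first note:
\begin{equation}\label{eq:last}
\text{for every $y$ in $X_{n+1}$, there is $t$ in $C\cap X_{n+1}$ such that $y\fin_t C$.}
\end{equation}
Indeed, merging $I$ with the next summand shows that $(M,C)$ is a copy of $(M,D)$. So $y\fin_t C$ for some $t$ in $C$. An automorphism of the merged summand that fixes a support of $y$ then moves $t$ into $X_{n+1}$.

If $m=n$, then $V=X_{n+1}$ and we are done. Suppose that $m<n$, and write $B=B_0\cup X_{n+1}$, where $B_0$ is the union of the remaining $n-1$ faces. Since $(V,V\cap B)$ is a copy of $(M,D)$, there is $e$ in $V\cap B$ with $x\fin_e V\cap B$. We show that this $e$ works.

Let $b=(b_0,b_1)$, with $b_0$ in $B_0$ and $b_1$ in $X_{n+1}$. Take $t$ for $b_1$ as in \eqref{eq:last}, and add to $b_0$ the entries of $t$ outside $V$. By \A{n-1} and Lemma~\ref{lem:indep}, we have $b_0\perp_{t'}V$ for some $t'$ in $V\cap B$. Enlarge $t'$ to contain $e$ and the entries of $t$ in $V$.

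Let $v$ be a tuple of $V$. Every $v'\equiv_{t'}v$ satisfies $v'\equiv_{t'b_0}v$. Also $(v,t',b_0)\fin_t b_1$, by \eqref{eq:last} and symmetry. Hence $v\fin_{t'}b$.

The tuples $x'\equiv_e x$ have finitely many types over $t'\cup P$. By Lemma~\ref{lem:finite}, each of them is realized by some $v$ in $V$, and so has finitely many extensions to $t'\cup b\cup P$. Thus $x\fin_e b$.
\end{proof}

Let $\Lambda_m$ be the normal subgroup of $\Lambda$ that fixes $U_1\cup\dots\cup U_m$ pointwise.

\begin{prop}\label{prop:commutator}
For $0\leq m\leq n$, the orbits of $\Lambda_m$ on $\X$ are open.
\end{prop}

\begin{proof}
The case $m=0$ is Lemma~\ref{lem:open}. Assume the result for $m-1$. Applying it to tuples that contain a given tuple $e$ of $D$, we see that the stabilizer of $e$ in $\Lambda_{m-1}$ also has open orbits.

Each $\X(x,e)$ contains a type realized in $M$, since $[x,e]$ is $N$-rational. So every $\Lambda$-orbit contains such a type. As $\Lambda_m$ is normal, it is enough to show that $\Lambda_m q$ is a neighborhood of $q=\tp(x/D\cup P)$ when $x$ lies in $M$.

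Take $\rho$ and $e$ from Lemma~\ref{lem:shift}, and enlarge $e$ so that it controls $x$. Let $H\subseteq\Lambda_{m-1}$ be the stabilizer of both $e$ and $\rho q$. Consider
\[\mathcal Z=\{\tp(x',\rho x/D\cup P) : x'\equiv_e x\}.\]
By Lemmas~\ref{lem:shift} and~\ref{lem:finite}, this is a compact subset of $\X$. It consists of the types of pairs whose first component has its type in $\X(x,e)$ and whose second component has type $\rho q$. So it is invariant under $H$.

The $H$-orbits on $\mathcal Z$ are the traces of the orbits of the stabilizer of $e$ in $\Lambda_{m-1}$. They are therefore open in $\mathcal Z$, hence compact and finite in number. Their projections are the $H$-orbits on $\X(x,e)$. These are again compact and finite in number, hence open. Thus $Hq$ is a neighborhood of $q$.

Finally, let $\psi\in H$ and put $\psi'=\psi\rho^{-1}\psi^{-1}\rho\in\Lambda_{m-1}$. Since $\rho$ fixes $U_m$ pointwise and $\psi$ preserves $U_m$, we have $\psi'\in\Lambda_m$. Since $\psi$ fixes $\rho q$, we have $\psi'q=\psi q$. So $Hq\subseteq\Lambda_m q$.
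\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:levels}]
Suppose that $T$ is categorical over $P$ in $\aleph_0,\dots,\aleph_n$, with $n\geq1$. By induction, \A{n-1} holds. If \A{n} fails, take the blueprint given by Proposition~\ref{prop:standard}. The group $\Lambda_n$ is trivial, so $\X$ is discrete by Proposition~\ref{prop:commutator}. For each $x$ in $M$, some $\X(x,e)$ is then a single point, which means that $e$ is a base of $x$ in $D$. This contradicts the choice of the blueprint.
\end{proof}

\begin{rmq}
Proposition~\ref{prop:completions} also produces points. If $T$ is categorical over $P$ in $\aleph_0,\dots,\aleph_n$, then $\mathcal E_N$ has a point whenever $|N|\leq\aleph_{n+1}$. If this holds for all $n$, then every $\mathcal E_N$ has exactly one point. So the existence property considered by Gaifman \cite{Gai74} follows from uniqueness below $\aleph_\omega$, and no topos of the Malitz--Gregory kind occurs in such a family.
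\end{rmq}

\section{Final remarks}

We close with three questions that the arguments above leave open.
\begin{enumerate}
\item Theorem~\ref{thm:levels} locates the first cardinal where categoricity over $P$ fails. Does it then fail in every larger cardinal? Our construction does not show this, because completions are only guaranteed to exist up to that cardinal.
\item Can the hypothesis on cardinal arithmetic be removed from Shelah's theorem for $L_{\omega_1,\omega}$ \cite{She83}? We used first-order compactness throughout, and we used that isomorphisms fix $P$.
\item Is there a version of the conditions \A{n} for an arbitrary connected atomic geometric morphism, stated in terms of categories of atoms as in \cite{Mar25}, that characterizes when all its fibers have exactly one point?
\end{enumerate}

\end{document}
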